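\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{Th}{Theorem}[section]
\newtheorem{prop}[Th]{Proposition}
\newtheorem{lem}[Th]{Lemma}
\newtheorem{hyp}[Th]{Hypothesis}
\numberwithin{equation}{section}

\def\R{\mathbb R}\def\C{\mathbb C}
\def\eps{\varepsilon}
\def\dd{\,\mathrm d}\def\e{\mathrm e}
\def\DD{\mathcal D}\def\EE{\mathcal E}\def\VV{\mathcal V}
\def\HH{\mathcal H}\def\Sad{\mathcal S}
\def\Dl{D_{\mathrm{loc}}}\def\Df{D_{\mathrm{fl}}}
\def\re{\mathrm{Re}\,}\def\im{\mathrm{Im}\,}
\def\Hess{\mathrm{Hess}\,}\def\dist{\mathrm{dist}}
\def\one{\mathbf 1}

\title{Small eigenvalues of the low temperature linear Boltzmann equation at all collision frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to a factor $1+o(1)$, all the small eigenvalues of the linear Boltzmann operator with a Morse potential, in any dimension and with no relation between the temperature and the collision frequency. This describes the whole Kramers turnover for a class of models which contains linear relaxation and hard spheres. When collisions are rare, the Eyring--Kramers formula gives way to a formula counting Hamiltonian flights between the wells.
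\end{abstract}

\section{Introduction}

A particle which moves in a potential with several wells, and collides with a cold gas, changes well at an exponentially small rate. Kramers \cite{Kr} observed that this rate is not monotone in the strength $\gamma$ of the coupling with the gas. Frequent collisions slow down the passage over the barrier, while rare collisions leave the particle free to come back. Finding the rate for all $\gamma$ is known as the turnover problem.

For the linear relaxation Boltzmann equation, whose hypocoercivity was established in \cite{He,DMS}, Robbe \cite{Ro} proved that there is one exponentially small eigenvalue for each well. Normand \cite{No2} then found an equivalent of these eigenvalues. Both works take $\gamma=1$. Here $\gamma>0$ is arbitrary, and the collision operator $\mathcal C$ in
$$\partial_tf+v\cdot\partial_xf-\partial_xV\cdot\partial_vf=\gamma\,\mathcal C(f),\qquad (x,v)\in\R^d\times\R^d,$$
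is not restricted to relaxation. Let $h$ be the temperature and $H=V(x)+|v|^2/2$. With $f=u\e^{-H/h}$, the equation takes the form $\partial_tu+Pu=0$, where
$$P=X+\gamma Q,\qquad X=v\cdot\partial_x-\partial_xV\cdot\partial_v .$$
We work in $L^2(\mu)$, with $\mathrm d\mu=(2\pi h)^{-d}\e^{-H/h}\dd x\dd v$. The operator $Q$ acts only on the variable $w=v/\sqrt h$, in which it does not depend on $h$. We write $\Pi$ for the average in $w$ with respect to the standard Gaussian measure.

\begin{hyp}\label{hV}
$V$ is a smooth Morse function, bounded from below, with bounded Hessian, and $|\nabla V|\geq1/C$ outside a compact set. Its local minima are $m_1,\dots,m_n$, with $n\ge2$.
\end{hyp}

\begin{hyp}\label{hQ}
On the Gaussian $L^2$ space, $Q=\nu-K$ is real, symmetric and non-negative, commutes with $w\mapsto-w$, and its kernel consists of the constants. The function $\nu$ is continuous and even, $\nu(w)\asymp(1+|w|)^\alpha$ for some $\alpha\in[0,1]$, and $\nu^{-1/2}K\nu^{-1/2}$ is compact.
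\end{hyp}

The relaxation model is $Q=1-\Pi$, with $\nu=1$ and $\alpha=0$. For $\gamma=1$, $hP$ is then unitarily equivalent to the operator of \cite{Ro}. A hard sphere in a three-dimensional gas of identical spheres satisfies Hypothesis \ref{hQ} with $\alpha=1$ (see \cite{Gr}). In that case $\gamma$ is proportional to $\sqrt h$ times the density of the gas.

Let $\Omega_j$ be the basin of $m_j$ for the flow of $-\nabla V$, and
$$M_j=\mu(\Omega_j\times\R^d)=(1+o(1))\,(\det\Hess V(m_j))^{-1/2}\,\e^{-V(m_j)/h}.$$
For $a\in\C^n$ we put $\theta_a=\sum a_j\one_{\Omega_j}$ and $|a|^2=\|\theta_a\|^2=\sum M_j|a_j|^2$. The eigenvalues of a quadratic form $D$ with respect to this norm are denoted by $\lambda_1(D)\le\dots\le\lambda_n(D)$. Three forms will appear.

Let $\Sad$ be the set of separating saddle points, that is, of critical points $s$ of index one at which the two local components of $\{V<V(s)\}$ belong to different global components. In these components we choose minima $m_{s^+}$ and $m_{s^-}$, and we put $b_s=a_{s^+}-a_{s^-}$. Let $-\omega_s^2$ be the negative eigenvalue of $\Hess V(s)$. The form of transition state theory is
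$$T(a)=\sum_{s\in\Sad}F_s|b_s|^2,\qquad F_s=\frac{\omega_s\,\e^{-V(s)/h}}{2\pi|\det\Hess V(s)|^{1/2}} .$$
The Eyring--Kramers form is
$$\Dl(a)=\sum_{s\in\Sad}\kappa_s(\gamma)F_s|b_s|^2 .$$
The coefficient $\kappa_s(\gamma)>0$ is defined in \eqref{kappa} and depends only on $\gamma$, $Q$ and $\Hess V(s)$. We shall see that it tends to $1$ as $\gamma\to0$ and that $\gamma\kappa_s(\gamma)$ has a finite positive limit as $\gamma\to\infty$.

Finally, let $(x_t,v_t)$ be the Hamiltonian trajectory starting at $(x,v)$, and $\nu_t=\nu(v_t/\sqrt h)$. The free flight form is
\begin{gather*}
\Df(a)=\sum_{i<j}c_{ij}|a_i-a_j|^2,\\
c_{ij}=\int_{\Omega_i\times\R^d}\Big(\int_0^\infty\one_{\Omega_j}(x_t)\,\gamma\nu_t\,\e^{-\gamma\int_0^t\nu_{t'}\dd t'}\dd t\Big)\gamma\nu\dd\mu .
\end{gather*}
Thus $c_{ij}=c_{ji}$ counts, at equilibrium and per unit time, the flights between two collisions which begin in $\Omega_i$ and end in $\Omega_j$. We set
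$$\eps=\min(\gamma,1/\gamma),\qquad \Lambda=|\log h|\ \text{ if }\alpha=0,\qquad \Lambda=h^{-\alpha/2}\ \text{ if }\alpha>0 .$$

\begin{Th}\label{main}
Assume Hypotheses \ref{hV} and \ref{hQ}.
\begin{enumerate}[i)]
\item There are $h_0,\delta,c,C>0$ such that, for $h\le h_0$ and all $\gamma>0$, the spectrum of $P$ in $\{\re z\le\delta\eps\}$ consists of $n$ real semisimple eigenvalues
$0=\lambda_1<\lambda_2\le\dots\le\lambda_n\le\eps\e^{-c/h}$. In this half-plane,
$$\|(P-z)^{-1}\|\le\frac C{\min_k|z-\lambda_k|}+\frac C\gamma .$$
\item If $h\to0$ and $\gamma\Lambda\to\infty$, then $\lambda_k=(1+o(1))\lambda_k(\Dl)$ for every $k$.
\item If $h\to0$ and $\gamma\to0$, then $\lambda_k=(1+o(1))\lambda_k(\Df)$ for every $k$.
\end{enumerate}
\end{Th}

The two regimes overlap and cover all values of $\gamma$. Nothing is assumed about the Hamiltonian flow or about the critical values. Note that $K$ is absent from iii): to leading order, only the frequency of the collisions matters, and each of them acts as a complete thermalization. In unimolecular rate theory this is called the strong collision assumption \cite{Sl,HTB}.

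The second theorem evaluates the rates. A \emph{saddle connection} is a non-constant Hamiltonian trajectory which tends to some $(s,0)$, $s\in\Sad$, as $t\to-\infty$ and to an equilibrium as $t\to+\infty$. A \emph{separable double well} is a potential $U(x_1)+U_\perp(x_2,\dots,x_d)$, where $U$ has three critical points and $U_\perp$ has one (the second term is absent if $d=1$).

\begin{Th}\label{expl}
Under the same hypotheses, the following holds as $h\to0$.
\begin{enumerate}[i)]
\item If $Q=1-\Pi$, then $\kappa_s(\gamma)=\int_0^\infty\gamma\e^{-\gamma t}\tanh(\omega_st)\dd t$. If moreover $V$ is a separable double well, then uniformly in $\gamma>0$
$$\lambda_2=(1+o(1))\,F_s\Big(\frac1{M_1}+\frac1{M_2}\Big)\,\kappa_s(\gamma)\tanh\frac{\gamma|\log h|}{2\omega_s}.$$
\item Suppose that $\alpha>0$ and that there is no saddle connection. If $\gamma\to0$ and $\liminf\gamma h^{-\alpha/2}>0$, then $\lambda_k=(1+o(1))\lambda_k(T)$. In particular, transition state theory is then asymptotically exact for hard spheres at any fixed density.
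\item If $\gamma\to0$ and $d\ge2$, then
$$c\min(1,\gamma\Lambda)\,\lambda_k(T)\le\lambda_k\le C\gamma h^{1-d-\alpha/2}\,\lambda_k(T).$$
\item For each $d\ge2$ there is a potential with three critical points and no saddle connection, equal to a separable double well near these points, such that $\lambda_2=(1+o(1))\lambda_2(T)$ for $Q=1-\Pi$ and $h^{1/8}\ll\gamma\ll1$.
\end{enumerate}
\end{Th}

By i) and iv), two potentials which agree near their critical points can have spectral gaps differing by a power of $h$. So for $d\geq2$ a global quantity such as $\Df$ cannot be avoided. We do not address the purely dynamical question of when $c_{ij}$ takes the value predicted by the statistical (RRKM) theory of reactions.

At fixed friction, sharp asymptotics are known for the Witten Laplacian \cite{HKN}, for Kramers--Fokker--Planck operators \cite{HHS,BLM} and the associated process \cite{LRS}, and for a class of pseudodifferential collision operators \cite{No1}. The closest result is \cite{No2}, which gives Theorem \ref{main} ii) for $Q=1-\Pi$, $\gamma=1$ and generic $V$, with a prefactor written as a double integral. In these works the prefactor is read off at the critical points. The turnover has been studied by formal methods: see \cite{MM} for the Fokker--Planck equation, \cite{SW} for the one-dimensional relaxation model, \cite{BB} for several degrees of freedom, and the review \cite{HTB}. The idea of expressing rates through the times between barrier crossings goes back to \cite{Sl}.

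Our proof starts from a hypocoercive estimate modulo $n$ dimensions, in the spirit of \cite{He,DMS,Ro}. PT-symmetry, used as in \cite{HHS,Ro}, then leads to the even-parity variational principle of transport theory \cite{Vl} (see \cite{BFLS} for a related use of Schur complements). The main step concerns small $\gamma$. A positive commutator estimate shows that the part of an eigenfunction which is out of local equilibrium is carried by velocities $|v|\gg\sqrt h$. There the compact operator $K$ is negligible, and the problem can be solved along each trajectory.

Section 2 contains the hypocoercive estimate, and Section 3 the reduction to a quadratic form. This form is computed in Section 4 for $\gamma$ bounded from below, and in Section 5 for $\gamma\to0$. Section 6 completes the proofs of the theorems. In Section 7 we show that the solutions follow an $n$-state master equation for all times.\bigskip

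\textbf{Notation:} $(\cdot,\cdot)$ and $\|\cdot\|$ refer to $L^2(\mu)$. The positive constants $c,C$ may change from line to line and do not depend on $h$, $\gamma$, $a$ or the functions involved. We always take $h$ small. The words even and odd refer to $v$, and $u=u_e+u_o$ is the corresponding decomposition.

\section{Hypocoercivity modulo the wells}

Let $\VV_\pm$ be the space with norm $\|g\|_\pm=\|\nu^{\pm1/2}g\|$, and
$$\DD=\{u\in\VV_+\ |\ Xu\in\VV_-\}.$$
The vector field $X$ is globally Lipschitz, so truncation and Friedrichs' lemma show that $C_0^\infty$ is dense in $\DD$. As $X$ preserves $\mu$, it is antisymmetric on $\DD$. The operator $\nu^{-1/2}Q\nu^{-1/2}$ is a compact perturbation of the identity in the variable $w$, hence has a gap above its kernel. Therefore
\begin{equation}\label{micro}
(Qg,g)\asymp\|(1-\Pi)g\|_+^2,\qquad\text{and}\quad(Q^{-1}g,g)\asymp\|g\|_-^2\ \text{ for odd }g .
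\end{equation}
Let $a(u)_j$ be the $\mu$-average of $u$ on $\Omega_j\times\R^d$, so that $u\mapsto\theta_{a(u)}$ is an orthogonal projection, and put
$$N(u)=\|(1-\Pi)u\|_+^2+\|Xu\|_-^2 .$$

\begin{prop}\label{poinc}
For $u\in\DD$ and $a=a(u)$, we have $\|u-\theta_a\|_+^2+T(a)\le CN(u)$.
\end{prop}

We need some facts about the landscape. Following the gradient flow, one sees that $V\ge c|x|-C$, and that the $\Omega_j$ cover $\R^d$ up to a null set. The numbers $V(s)$, $s\in\Sad$, are called separating values. Components of sublevel sets merge only at points of $\Sad$. By induction on the separating values, two minima $m_i\neq m_j$ in the same component of $\{V<E\}$ are thus joined by a chain of pairs $\{s^-,s^+\}$ with $V(s)<E$. This gives
\begin{equation}\label{chain}
|a_i-a_j|^2\le C\e^{\sigma/h}T(a),
\end{equation}
where $\sigma$ is the largest separating value less than $E$. Since $V(s)>V(m_{s^\pm})$, we also have
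\begin{equation}\label{Tsmall}
T(a)\le\e^{-c/h}|a|^2 .
\end{equation}

For $s\in\Sad$, let $e_s$ be the unit eigenvector for $-\omega_s^2$ which points to the side $+$. The local stable manifold $\Sigma_s$ of $s$ for $-\nabla V$ is a hypersurface orthogonal to $e_s$ at $s$, and it cuts a small fixed neighbourhood of $s$ into two sides. Fix a mollifier $\rho$ supported in the unit ball, and let $\theta_a^\sharp=\theta_a*h^{-d/2}\rho(\cdot/\sqrt h)$.

\begin{lem}\label{geom}
Near $s\in\Sad$, almost everywhere on the side $\pm$ of $\Sigma_s$,
\begin{equation}\label{sides}
F_s|\theta_a-a_{s^\pm}|^2\le\e^{-c/h}T(a).
\end{equation}
Moreover, for all $R\ge0$,
\begin{equation}\label{moll}
\int_{\dist(x,\Sad)\ge R\sqrt h}\big(|\theta_a^\sharp-\theta_a|^2+h|\nabla\theta^\sharp_a|^2\big)\dd\mu\le C(\e^{-cR^2}+\e^{-c/h})\,T(a).
\end{equation}
\end{lem}

\begin{proof}
A gradient trajectory starting near $s$ on the side $\pm$ enters the component of $\{V<V(s)\}$ which contains $m_{s^\pm}$. So \eqref{sides} follows from \eqref{chain}.

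The integrand in \eqref{moll} is at most $C\,\mathrm{osc}(x)^2$, where $\mathrm{osc}(x)$ is the essential oscillation of $\theta_a$ on $B(x,\sqrt h)$. It vanishes near the minima. Any other point $x_0\notin\Sad$ has a neighbourhood from which almost every gradient trajectory enters one and the same component of $\{V<V(x_0)\}$. For a regular point this follows by flowing for a short time. For a critical point it holds because the local part of $\{V<V(x_0)\}$ lies in one component. By \eqref{chain}, on a smaller neighbourhood of $x_0$,
$$\mathrm{osc}(x)^2\le C\e^{(V(x)-c)/h}T(a).$$
By \eqref{sides}, the same is true near $s\in\Sad$ if $B(x,\sqrt h)$ does not meet $\Sigma_s$. By compactness, such points contribute $O(\e^{-c/h})T(a)$ in the region $V\le\max_\Sad V+1$. So does the complement of this region, by \eqref{chain} with $E=+\infty$.

At the remaining points, $B(x,\sqrt h)$ meets some $\Sigma_s$. There $\mathrm{osc}(x)^2\le C\e^{V(s)/h}T(a)$ and $V(x)\ge V(s)+c|x-s|^2-Ch$. A Gaussian integration gives \eqref{moll}.
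\end{proof}

Let $W=-h\Delta+\nabla V\cdot\nabla$, acting on the functions of $x$ in $L^2(\mu)$. It is essentially selfadjoint on $C_0^\infty$, with form $h\|\nabla f\|^2$, and $hW$ is unitarily equivalent to the Witten Laplacian.

\begin{lem}\label{aux}
If $u\in\DD$ and $f=(1+W)^{-1}\Pi u$, then $\|\Pi u-f\|^2+h\|\nabla f\|^2\le CN(u)$. The only property of $V$ used here is that its Hessian is bounded.
\end{lem}

\begin{proof}
For $\varphi\in C_0^\infty(\R^d_x)$ we have $X^2\varphi=-W\varphi+(\Hess\varphi\,v\cdot v-h\Delta\varphi)$, and the last term is annihilated by $\Pi$. Hence
$$(W\varphi,\Pi u)=(X\varphi,Xu)+\big(\Hess\varphi\,v\cdot v-h\Delta\varphi,(1-\Pi)u\big).$$
Now $\|X\varphi\|_+^2\le Ch\|\nabla\varphi\|^2$, and Bochner's formula reads
$$h^2\|\Hess\varphi\|^2=\|W\varphi\|^2-h(\Hess V\,\nabla\varphi,\nabla\varphi).$$
Thus $|(W\varphi,\Pi u)|^2\le C(\|W\varphi\|^2+h\|\nabla\varphi\|^2)N(u)$. By density we may take $\varphi=f$. Then $Wf=\Pi u-f$ and $(Wf,\Pi u)=\|Wf\|^2+h\|\nabla f\|^2$.
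\end{proof}

\begin{lem}\label{macro}
If $f$ depends only on $x$ and $a=a(f)$, then $\|f-\theta_a\|^2+T(a)\le Ch\|\nabla f\|^2$.
\end{lem}

\begin{proof}
Let $a'_j$ be the Lebesgue average of $f$ on $B(m_j,\sqrt h)$. Join $m_{s^-}$ to $m_{s^+}$ by a fixed polygonal path which passes once through $s$, in the direction $e_s$, and otherwise stays in $\{V<V(s)\}$. Cover it by a chain of balls $B_k$ of radius $\sqrt h$, with $B_0$ centred at $s$, the extreme balls centred at the minima, $B_{k+1}\subset2B_k$, and bounded overlap of the $2B_k$. On $2B_k$ we have $V\le V(s)-ck^2h+Ch$. The Poincar\'e inequality in $2B_k$ gives, for the Lebesgue averages,
$$|f_{B_{k+1}}-f_{B_k}|^2\le C\e^{V(s)/h-ck^2}\,h\int_{2B_k\times\R^d}|\nabla f|^2\dd\mu .$$
Summing with the Cauchy--Schwarz inequality, we get $T(a')\le Ch\|\nabla f\|^2$.

By \cite{HS,HKN} (see also \cite[Section 2]{Ro}), there is $\tau>0$ such that the spectral projection $\pi$ of $W$ on $[0,\tau[$ has rank $n$ for small $h$. Thus $\|(1-\pi)\varphi\|^2\le Ch\|\nabla\varphi\|^2$. By \eqref{moll} with $R=0$ and \eqref{Tsmall},
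$$\|(1-\pi)\theta_{b}\|^2\le CT(b)\le \e^{-c/h}\|\theta_b\|^2\qquad(b\in\C^n).$$
So the $\pi\theta_b$ fill the range of $\pi$. Since $g=f-\theta_a$ is orthogonal to all the $\theta_b$, it follows that $\|\pi g\|\le\e^{-c/h}\|g\|$. Therefore
$$\|g\|^2\le2\|(1-\pi)g\|^2\le Ch\|\nabla f\|^2+CT(a).$$
On the other hand $|a'-a|\le C\|g\|$, so that $T(a)\le2T(a')+\e^{-c/h}\|g\|^2$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{poinc}]
Take $f$ as in Lemma \ref{aux}. Then $\|u-f\|_+^2$ and $|a(u)-a(f)|^2$ are at most $CN(u)$. We conclude with Lemma \ref{macro} and \eqref{Tsmall}, the norms $\|\cdot\|$ and $\|\cdot\|_+$ being proportional on functions of $x$.
\end{proof}

\section{PT-symmetry and even functions}

The domain of $P$ is $\{u\in\DD\ |\ Xu+\gamma Qu\in L^2(\mu)\}$. On it, $\re(Pu,u)=\gamma(Qu,u)$. Let $\DD_e$ be the even part of $\DD$, and choose $c_0>0$ with $Q\ge c_0$ on odd functions. For real $z\le c_0\gamma/4$, the form
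$$\EE_z(u,\varphi)=\gamma(Qu,\varphi)+\big((\gamma Q-z)^{-1}Xu,X\varphi\big)$$
is closed on $\DD_e$ by \eqref{micro}. We call $S_z$ the associated selfadjoint operator, and we write $\EE=\EE_0$ and $\EE(u)=\EE(u,u)$. Then
\begin{equation}\label{EN}
\EE(u)\asymp\gamma\|(1-\Pi)u\|_+^2+\gamma^{-1}\|Xu\|_-^2\ \ge\ \eps N(u).
\end{equation}
Since $X$ reverses parity, the equation $(P-z)u=f$ is equivalent to
\begin{equation}\label{schur}
\begin{gathered}
u_e\in\DD_e,\qquad u_o=(\gamma Q-z)^{-1}(f_o-Xu_e),\\
\EE_z(u_e,\varphi)-z(u_e,\varphi)=(f_e,\varphi)+\big((\gamma Q-z)^{-1}f_o,X\varphi\big)\quad\forall\varphi\in\DD_e .
\end{gathered}
\end{equation}
Indeed the last line says that $Xu_o=f_e-(\gamma Q-z)u_e$, which belongs to $\VV_-$. For $z<0$ the system is solved by the Lax--Milgram lemma, so $P$ is maximal accretive. If $Ju(x,v)=u(x,-v)$, then $JPJ\subset P^*$, and equality holds by maximality. Hence $P$ is symmetric for the Hermitian form $[u,u']=(Ju,u')$.

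\begin{proof}[Proof of Theorem \ref{main} i)]
Let first $\re z\le c_0\gamma/4$, $\im z\ne0$ and $f=(P-z)u$. The real part of $(f,u)$ and the imaginary part of $[f,u]$ give
$$\|u_o\|^2\le\frac14\|u\|^2+\frac{\|f\|\|u\|}{c_0\gamma},\qquad\|u_e\|^2-\|u_o\|^2\le\frac{\|f\|\|u\|}{|\im z|}.$$
The same holds for $P^*$. So $P-z$ is invertible and
\begin{equation}\label{imag}
\|(P-z)^{-1}\|\le2/|\im z|+4/(c_0\gamma).
\end{equation}

We turn to real $z$, and denote by $\lambda_k(S_z)$ the min-max values of $S_z$. Proposition \ref{poinc} and \eqref{EN} give $\lambda_{n+1}(S_0)\ge c\eps$. We also have $\lambda_n(S_0)\le\eps\e^{-c/h}$. For $\gamma\ge1$ this is seen with the test functions $\theta^\sharp_a$. For $\gamma\le1$ we take
$$u=\sum a_j\,\chi(H-V(m_j))\one_{\Omega_j},$$
where $\chi$ is a cut-off with small support, equal to $1$ near $0$. Then $Xu=0$ and $\|u-\theta_a\|_+\le\e^{-c/h}|a|$.

For $0\le z\le z'\le c_0\gamma/4$ we have $\EE_z\le\EE_{z'}\le(1+C(z'-z)/\gamma)\EE_z$. For $k\le n$, the map $z\mapsto\lambda_k(S_z)$ is therefore $\frac12$-Lipschitz on this interval, and it has a unique fixed point $\lambda_k\le\eps\e^{-c/h}$. Take $\delta$ small and $z\in[0,\delta\eps]$. By \eqref{schur}, the dimension of $\ker(P-z)$ is the number of $k$ with $\lambda_k=z$. Only the constants satisfy $\EE(u)=0$, so $0=\lambda_1<\lambda_2$. Moreover, with $\Delta_z=\min_k|z-\lambda_k|\le\delta\eps$,
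$$\dist(z,\mathrm{Spec}\,S_z)\ge\Delta_z/2 .$$
The right-hand side of the last equation in \eqref{schur} is at most $C\|f\|\,\|(1+S_z/\gamma)^{1/2}\varphi\|$. If $\Delta_z>0$, the spectral theorem thus provides a unique solution, with $\|(1+S_z/\gamma)^{1/2}u_e\|\le C\|f\|/\Delta_z$. Since $\|u_o\|\le C\gamma^{-1}\|f\|+C\gamma^{-1/2}\EE(u_e)^{1/2}$, we obtain $\|(P-z)^{-1}\|\le C/\Delta_z$.

A Neumann series extends this bound to $z+iy$ for $|y|\le c\Delta_z$. The rest of the half-plane is covered by \eqref{imag} and by accretivity. The resulting estimate shows that the $\lambda_k$ are simple poles of the resolvent, hence semisimple.
\end{proof}

Let $\Pi_0$ be the spectral projection for $\lambda_1,\dots,\lambda_n$, and $\HH_0$ its range. Integrating the resolvent on $|z|=2\eps\e^{-c/h}$, we find $\|\Pi_0\|\le C$ and $\|P\Pi_0\|\le C\eps\e^{-c/h}$. As $c_0\gamma\|u_o\|^2\le\re(Pu,u)$, we get $\|u_o\|\le\e^{-c/h}\|u\|$ on $\HH_0$. So $[\cdot,\cdot]$ is a scalar product on $\HH_0$, with $[u,u]=(1+O(\e^{-c/h}))\|u\|^2$, and $P|_{\HH_0}$ is selfadjoint for it.

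Consider a sequence of parameters $(h,\gamma)$ with $h\to0$. We call a family of non-negative real quadratic forms $D$ \emph{admissible} if, for every $\eta>0$, there is $C_\eta$ such that, far enough in the sequence:
\begin{itemize}
\item[(L)] $\EE(u)\ge(1-\eta)D(a(u))$ for all real $u\in\DD_e$;
\item[(U)] for all $a\in\R^n$, some real $u_a\in\DD_e$ satisfies
$$\EE(u_a)\le(1+\eta)D(a),\qquad\eps\|u_a-\theta_a\|^2\le C_\eta D(a).$$
\end{itemize}

\begin{prop}\label{red}
The map $u\mapsto a(u)$ is a bijection from $\HH_0$ to $\C^n$, and $\|u-\theta_{a(u)}\|\le\e^{-c/h}\|u\|$ on $\HH_0$. If $D$ is admissible, then
$$[Pu,u]=(1+o(1))D(a(u))$$
uniformly on $\HH_0$. In particular $\lambda_k=(1+o(1))\lambda_k(D)$.
\end{prop}

\begin{proof}
As $P$ is real, we may take $u\in\HH_0$ real. Put $f=Pu$ and $a=a(u)$. From \eqref{schur} with $z=0$ and $\varphi=u_e$,
$$\EE(u_e)=[Pu,u]+\gamma^{-1}(Q^{-1}f_o,f_o).$$
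Moreover $\|f\|^2\le2[Pu,Pu]\le2\lambda_n[Pu,u]$. Hence $\EE(u_e)=(1+O(\e^{-c/h}))[Pu,u]$. Proposition \ref{poinc} gives $\eps\|u_e-\theta_a\|^2\le C\EE(u_e)\le C\lambda_n\|u\|^2$, and the first two assertions follow.

The lower bound for $[Pu,u]$ is now (L). For the upper bound we take $\varphi=u_e-u_a$ in \eqref{schur}. By (L) and (U), $\eps\|\varphi\|^2+\EE(\varphi)\le C_\eta\EE(u_e)$. Thus
$$|\EE(u_e,\varphi)|\le C\|f\|\big(\|\varphi\|+\gamma^{-1/2}\EE(\varphi)^{1/2}\big)\le C_\eta(\lambda_n/\eps)^{1/2}\EE(u_e).$$
So $(1-o(1))\EE(u_e)\le\EE(u_e,u_a)$, and the Cauchy--Schwarz inequality yields $\EE(u_e)\le(1+\eta+o(1))D(a)$. The last assertion is the min-max principle.
\end{proof}

In the next two sections, all functions and vectors are real.

\section{Saddle points}

Near $s\in\Sad$ we use the variables $y=(x-s)/\sqrt h$ and $w$. With $A=\Hess V(s)$, put
$$X_s=w\cdot\partial_y-Ay\cdot\partial_w,\qquad\mathrm d\mu_s=(2\pi)^{-d}\e^{-(Ay\cdot y+|w|^2)/2}\dd y\dd w .$$
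Locally uniformly in $y$, the coefficients of $X$ tend to those of $X_s$, and $\mathrm d\mu=(1+o(1))\e^{-V(s)/h}\dd\mu_s$. We write $(\cdot,\cdot)_s$ and $\DD_s$ for the scalar product and the space $\DD_e$ of this model. Let $\vartheta=\one_{\{y\cdot e_s>0\}}*\rho$, so that $X_s\vartheta\in L^2(\mu_s)$, and let $F_s^0=F_s\e^{V(s)/h}$. We define
\begin{equation}\label{kappa}
\kappa_s(\gamma)=\frac1{F_s^0}\ \inf_{u\in\vartheta+\DD_s}\Big\{\gamma(Qu,u)_s+\gamma^{-1}(Q^{-1}X_su,X_su)_s\Big\},
\end{equation}
where $(Qu,u)_s$ means $(Q(u-\vartheta),u-\vartheta)_s$. The affine space $\vartheta+\DD_s$ does not depend on $\rho$.

\begin{lem}\label{ks}
The function $k_s(\gamma)=\gamma\kappa_s(\gamma)$ is positive, continuous, non-decreasing and bounded. Its limit is
$$k_s(\infty)=\frac1{F_s^0}\inf\big\{(Q^{-1}X_su,X_su)_s\ \big|\ u\in\vartheta+C_0^\infty(\R^d_y)\big\}.$$
\end{lem}

\begin{proof}
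Clearly $k_s$ is non-decreasing and bounded by the right-hand side. As $k_s/\gamma^2$ is non-increasing, $k_s$ is continuous.

Lemma \ref{aux} applies to the potential $Ay\cdot y/2$ with $h=1$. In this case $W$ is conjugate to a harmonic oscillator with lowest eigenvalue $\omega_s^2$. Hence $\|\varphi\|_+^2\le CN(\varphi)$ on $\DD_s$, and the infimum in \eqref{kappa} is attained. If it were zero, the minimizer would be constant, but $\vartheta+\DD_s$ contains no constant.

As $\gamma\to\infty$, the minimizers $\vartheta+\varphi_\gamma$ are such that $\varphi_\gamma$ is bounded in $\DD_s$ and $(1-\Pi)\varphi_\gamma\to0$. A weak limit of $\varphi_\gamma$ is a function of $y$ in the weighted space $H^1$, where $C_0^\infty$ is dense. We conclude by lower semicontinuity.
\end{proof}

\begin{prop}\label{loc}
If $h\to0$ and $\gamma\to\gamma_\infty\in\,]0,+\infty]$, then $\Dl$ is admissible.
\end{prop}

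\begin{proof}
We begin with (L). The form $\gamma\EE$ is non-decreasing in $\gamma$. By Lemma \ref{ks}, it is enough to treat a fixed value of $\gamma$, which we then let increase to $\gamma_\infty$. If (L) fails, there are $\eta>0$ and functions $u$ such that, along a subsequence and with $a=a(u)$,
$$T(a)=1,\qquad\EE(u)\le(1-\eta)\Dl(a),\qquad F_s^{1/2}b_s\to\beta_s .$$
Then $\sum\beta_s^2=1$. By Proposition \ref{poinc}, $\|u-\theta_a\|_+$ and $\|Xu\|_-$ are bounded.

Consider $F_s^{1/2}(u-a_{s^-})$ as a function of $(y,w)$. By \eqref{sides}, $F_s^{1/2}(\theta_a-a_{s^-})$ converges to $\beta_s\one_{\{y\cdot e_s>0\}}$ in $L^2_{\rm loc}(\R^d_y)$. After extraction, $F_s^{1/2}(u-a_{s^-})$ thus converges weakly to some $u_s$ in the model space $\VV_+$ over every set $\{|y|\le R\}$. Likewise $F_s^{1/2}Xu$ converges weakly in $\VV_-$, and its limit is $X_su_s$ in the sense of distributions. The bounds on $u-\theta_a$ and $Xu$ do not depend on $R$, so $u_s\in\beta_s\vartheta+\DD_s$. Since $Q$ is local in $x$, weak lower semicontinuity on the disjoint balls $B(s,R\sqrt h)$, followed by $R\to\infty$, gives
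$$\liminf\EE(u)\ge\sum_s\kappa_s(\gamma)\beta_s^2=\lim\Dl(a)>0,$$
a contradiction.

For (U), choose $\varphi_s$ such that $\vartheta+\varphi_s$ realizes $k_s(\gamma_\infty)$ up to a factor $1+\eta/2$. We take it even and in $C_0^\infty(\R^{2d})$ if $\gamma_\infty<\infty$, and in $C_0^\infty(\R_y^d)$ otherwise. Put
$$u_a=\theta^\sharp_a+\sum_sb_s\,\varphi_s\Big(\frac{x-s}{\sqrt h},\frac v{\sqrt h}\Big).$$
Let $R$ be large. By \eqref{sides}, $F_s^{1/2}(\theta_a^\sharp-a_{s^-}-b_s\vartheta)$ is $o(1)T(a)^{1/2}$ in $C^1(\{|y|\le R\})$. The balls $B(s,R\sqrt h)$ therefore contribute at most
$$(1+\eta/2)\sum_sk_s(\gamma_\infty)F_sb_s^2+o(1)T(a)$$
to $\gamma\EE(u_a)$. Outside them $u_a=\theta_a^\sharp$, and the contribution is at most $C(\e^{-cR^2}+o(1))T(a)$ by \eqref{moll}. Finally $\|u_a-\theta_a\|^2\le C_\eta T(a)$. As $\gamma\Dl\asymp T$ along the sequence and $\eps\le1/\gamma$, this proves (U).
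\end{proof}

\section{Free flights}

In this section $\gamma\le1$. Let $\Psi_t$ be the Hamiltonian flow, reparametrized so that time is measured by $\gamma\int\nu_{t'}\dd t'$. It preserves the measure $\gamma\nu\mu$, whose $L^2$ norm is $\|g\|_*=\gamma^{1/2}\|g\|_+$. The corresponding unitary group has generator $Y=(\gamma\nu)^{-1}X$, with domain $\DD$. Put $I(t)=\|\theta_a\circ\Psi_t-\theta_a\|_*^2$. By the definition of $c_{ij}$ and the spectral theorem,
\begin{equation}\label{Dfl}
\begin{split}
\Df(a)=\frac12\int_0^\infty\e^{-t}I(t)\dd t&=\big(-Y^2(1-Y^2)^{-1}\theta_a,\theta_a\big)_*\\
&=\min_{u\in\DD}\big(\|u-\theta_a\|_*^2+\|Yu\|_*^2\big).
\end{split}
\end{equation}

We first compare $\Df$ with $T$. For a separating value $\sigma$, let $Z_\sigma=\{\sigma\le H\le\sigma+h^{2/3}\}$. The \emph{gate} of $s\in\Sad$ is $G_s=(\Sigma_s\times\R^d)\cap Z_{V(s)}$. It carries the flux measure $(2\pi h)^{-d}|v\cdot\mathbf n|\e^{-H/h}\dd\Sigma_s\dd v$, where $\mathbf n$ is the unit normal. By Laplace's method its total flux is $(2+o(1))F_s$.

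A point of $G_s$ is \emph{$\ell$-isolated} if $v\cdot\mathbf n\ne0$ and its trajectory meets no gate at the times $t$ such that $0<|\int_0^t\nu_{t'}\dd t'|\le\ell$. Given $\ell=\ell(h)\ge1$, we say that $(\mathrm I_\ell)$ holds if, for each $s$, the points of $G_s$ which are not $\ell$-isolated have flux $o(F_s)$. This property does not involve $\gamma$.

\begin{prop}\label{tst}
If $(\mathrm I_\ell)$ holds, then $\Df\ge c\min(1,\gamma\ell)\,T$. If in addition $\gamma\ell\to\infty$, then $\Df=(1+o(1))T$.
\end{prop}

\begin{proof}
By \eqref{chain}, along a trajectory of energy $E$,
\begin{equation}\label{osc}
(\text{oscillation of }\theta_a)^2\le C\,T(a)\sum_{\sigma\le E}\e^{\sigma/h},
\end{equation}
the sum being over separating values. For bounded $E$, the integral $\int_{H\ge E}\nu\dd\mu$ is at most $h^{-C}\e^{-E/h}$. Hence the complement of the layers $Z_\sigma$ contributes $O(h^\infty)\gamma T(a)$ to $I(t)$.

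Fix $\sigma$, and choose one minimum in each component of $\{V<\sigma\}$. Define $\theta^\sigma$ like $\theta_a$, after replacing each $a_j$ with $V(m_j)<\sigma$ by the value at the minimum chosen in its component. By \eqref{chain}, $|\theta^\sigma-\theta_a|^2\le\e^{(\sigma-c)/h}T(a)$.

A gradient trajectory from $\{V\le\sigma+h^{2/3}\}$ either enters $\{V<\sigma\}$ or converges to a critical point of level $\sigma$. The local discussion in the proof of Lemma \ref{geom} then shows that, up to a null set, $\theta^\sigma$ is locally constant on $\{V\le\sigma+h^{2/3}\}$ away from the $\Sigma_s$ with $V(s)=\sigma$. Its jump $b'_s$ across such a $\Sigma_s$ satisfies $F_s|b_s'-b_s|^2\le\e^{-c/h}T(a)$. So, uniformly in $t$,
$$I(t)^{1/2}=\tilde I(t)^{1/2}+O(h^\infty)(\gamma T(a))^{1/2},\qquad\tilde I(t)=\sum_\sigma\|\one_{Z_\sigma}(\theta^\sigma\circ\Psi_t-\theta^\sigma)\|_*^2 .$$

Let $t\le\gamma\ell$. In flow-box coordinates at a gate, $\gamma\nu\mu$ is the product of $\mathrm dt$ and the flux. So the points whose $\Psi$-orbit meets an isolated point of $G_s$ during $[0,t]$ have measure $(2+o(1))tF_s$. These orbits contain no other point of a gate, and the increment of $\theta^\sigma$ along them is $\pm b_s'$.

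The points whose orbit meets a non-isolated point of $G_s$ have measure $t\,o(F_s)$. Along any orbit, the squared increment is at most $n\sum|b'_s|^2$, where each gate met is counted once, because a walk between components can be shortened to a simple path. Hence
$$\tilde I(t)=(2+o(1))\,t\,T(a)\qquad\text{uniformly for }t\le\gamma\ell .$$

For $t\le1$ we have $4\sin^2(t\xi/2)\le5\xi^2/(1+\xi^2)$, so $I(t)\le5\Df(a)$. The choice $t=\min(1,\gamma\ell)\ge\gamma$ gives the first assertion. If $\gamma\ell\to\infty$, then $I(t)=(2t+o(1))T(a)$ for each $t$. Since $I^{1/2}$ is subadditive, $I(t)\le C(1+t)^2T(a)$, and we conclude by dominated convergence in \eqref{Dfl}.
\end{proof}

\begin{lem}\label{iso}
Property $(\mathrm I_\ell)$ always holds with $\ell=c\Lambda$. If $\alpha>0$ and there is no saddle connection, it holds with $\ell=B\Lambda$ for every constant $B>0$.
\end{lem}

\begin{proof}
Take coordinates in which $s=0$ and $\Hess V(0)=\mathrm{diag}(-\omega^2,\omega_2^2,\dots,\omega_d^2)$. Then $\Sigma_s$ is a graph $x_1=O(|x'|^2)$, where $x'=(x_2,\dots,x_d)$. Apart from a fraction of the flux which is small for large $R$, the points of $G_s$ belong to
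$$\Gamma_R=\{|y|+|w|\le R,\ |w_1|\ge1/R\}.$$
It suffices to show that these points are isolated for $h\le h_0(R)$. By reversibility we only consider positive times, and we may suppose $w_1>0$. Put
$$\xi=\omega x_1+v_1,\qquad\zeta=(\omega x_1-v_1,\ \omega_2x_2,\dots,\omega_dx_d,\ v_2,\dots,v_d).$$
Then $\dot\xi=\omega\xi+O(|x|^2)$ and $\frac{\mathrm d}{\mathrm dt}|\zeta|\le C|x|^2$.

On bounded time intervals the motion in $(y,w)$ converges to the linear one, for which $w_1(t)=w_1\cosh\omega t$. So at a time $t_R$ the trajectory is in the cone $|\zeta|\le\xi/2$, with $\xi\le C_R\sqrt h$. It has not met $\Sigma_s$ again, since $v_1\ge\sqrt h/(2R)$ in the meantime.

As long as $\xi\le\xi_0$, with $\xi_0$ small and independent of $R$, the cone is forward invariant. In it we have $\dot\xi\asymp x_1\asymp v_1\asymp\xi$ and $|x'|\le C\xi$, so no gate is met. When $\xi$ reaches $\xi_0$,
$$\int\nu_t\dd t\ge c\int_{C_R\sqrt h}^{\xi_0}\Big(\frac\xi{\sqrt h}\Big)^\alpha\frac{\mathrm d\xi}\xi\ge c\Lambda .$$

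For the second assertion, take any sequence of such trajectories with $h\to0$. After extraction, the points at which $\xi=\xi_0$ converge. The trajectory of the limit has energy $V(s)$. It stays in the cone for all negative times, and so tends to $(s,0)$ as $t\to-\infty$.

Along it $\int_0^\infty|v_t|^\alpha\dd t=\infty$. Otherwise, as $v_t$ is bounded and $\alpha\le1$, it would have finite length and would tend to an equilibrium. Moreover its position is never a critical point of level $V(s)$, where its velocity would vanish. The gates of level $V(s)$ shrink to such points. By continuous dependence on a long bounded time interval, the trajectories of our sequence therefore achieve $\int\nu_t\dd t\ge ch^{-\alpha/2}\int|v_t|^\alpha\dd t>B\Lambda$ before they meet a gate.
\end{proof}

In particular
\begin{equation}\label{gain}
\gamma T(a)=o(1)\Df(a)\qquad\text{as }h\to0,\ \gamma\to0 .
\end{equation}
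The next lemma expresses that, away from the critical points, the force quickly removes a particle from the range of thermal velocities.

\begin{lem}\label{comm}
For all $M,\eta>0$ there is $R>0$ such that, for all $h$ and $\varphi\in\DD$,
$$\big\|\one_{\{|w|\le M,\ |\nabla V|\ge R\sqrt h\}}\,\varphi\big\|^2\le\eta\big(\|\varphi\|^2+\|X\varphi\|_-^2\big).$$
\end{lem}

\begin{proof}
Put $q=\nabla V/\sqrt h$, so that $Xw=-q$ and $Xq=\Hess V\,w$. For $\eta'=\eta/4$, let
$$\chi(r)=\min\big(1,\ (M(1+\eta')/r-\eta')_+\big).$$
This function is Lipschitz, non-increasing and compactly supported. It equals $1$ on $[0,M]$, and $(r\chi)'\ge-\eta'$. Consider
$$\psi=-\chi(|w|)\,\frac{w\cdot q}{R^2+|q|^2}.$$
With constants depending on $M$ and $\eta$, we have $|\psi|\nu^{1/2}\le C/R$ and
\begin{align*}
X\psi&=\frac{\chi(|w|)|q|^2+\chi'(|w|)(w\cdot q)^2/|w|}{R^2+|q|^2}+O(R^{-2})\\
&\ge\tfrac12\one_{\{|w|\le M,\ |q|\ge R\}}-\eta'-CR^{-2}.
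\end{align*}
For $\varphi\in C_0^\infty$ we have $\int(X\psi)\varphi^2\dd\mu=-2\int\psi\varphi X\varphi\dd\mu\le CR^{-1}\|\varphi\|\|X\varphi\|_-$. It remains to take $R$ large and to use the density of $C_0^\infty$.
\end{proof}

\begin{prop}\label{weak}
If $h\to0$ and $\gamma\to0$, then $\Df$ is admissible.
\end{prop}

\begin{proof}
Given $a$, write $D=\Df(a)$ and
$$u_a=(1-Y^2)^{-1}\theta_a=\frac12\int_\R\e^{-|t|}\theta_a\circ\Psi_t\dd t,\qquad p=u_a-\theta_a,\qquad g=Yu_a .$$
Then $u_a\in\DD$ is even, $g\in\DD$ is odd, and
\begin{equation}\label{pg}
Xu_a=\gamma\nu g,\qquad Xg=\gamma\nu p,\qquad D=\gamma\|p\|_+^2+\gamma\|g\|_+^2=-\gamma(\nu\theta_a,p).
\end{equation}
We claim that, uniformly in $a$,
\begin{equation}\label{key}
\gamma\|Kp\|_-^2+\gamma\|Kg\|_-^2=o(1)D .
\end{equation}
By compactness, the norm of $\nu^{-1/2}K\nu^{-1/2}\one_{\{|w|>M\}}$ tends to $0$ as $M\to\infty$. So it suffices to show that $\gamma\int_{|w|\le M}(p^2+g^2)\dd\mu=o(1)D$ for each fixed $M$.

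Given $\eta$, we apply Lemma \ref{comm} to $g$ and to $u_a-\theta_a^\sharp$. By \eqref{pg} and \eqref{moll}, the region $|\nabla V|\ge R\sqrt h$ contributes at most $C\eta D+C\gamma T(a)$. The remaining set $\{|w|\le M,\ |\nabla V|\le R\sqrt h\}$ has Lebesgue measure $O(h^d)$, since $V$ is a Morse function. Both $p$ and $g=\frac12\int\mathrm{sgn}(t)\e^{-|t|}\theta_a\circ\Psi_t\dd t$ are bounded by the oscillation of $\theta_a$ along the trajectory. So \eqref{osc} gives $p^2+g^2\le C\e^{H/h}T(a)$, and this set contributes at most $C_{M,R}\,\gamma T(a)$. In view of \eqref{gain}, the claim follows.

We now prove (U). Since $Q\theta_a=0$ and $\nu g=Qg+Kg$,
\begin{align*}
\EE(u_a)&=\gamma(Qp,p)+\gamma(Q^{-1}\nu g,\nu g)\\
&=D-\gamma(Kp,p)+\gamma(Kg,g)+\gamma(Q^{-1}Kg,Kg).
\end{align*}
This is $(1+o(1))D$ by \eqref{key}. Moreover $\eps\|p\|^2\le CD$.

For (L), let $u\in\DD_e$ and $a=a(u)$. By the positivity of $Q$,
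$$\EE(u)\ge2\gamma(Qu,p)-\gamma(Qp,p)+2(Xu,g)-\gamma(Qg,g).$$
We have $(Xu,g)=-\gamma(\nu u,p)$ and $Qu=(\nu-K)(u-\theta_a)$. By \eqref{pg}, the right-hand side is thus equal to
$$D-2\gamma(u-\theta_a,Kp)+\gamma(Kp,p)+\gamma(Kg,g).$$
Proposition \ref{poinc} and \eqref{EN} give $\gamma\|u-\theta_a\|_+^2\le C\EE(u)$. With \eqref{key} we get
$$\EE(u)\ge(1-o(1))D-o(1)(\EE(u)D)^{1/2},$$
which implies (L).
\end{proof}

\section{The turnover}

\begin{proof}[End of the proof of Theorem \ref{main}]
Point iii) follows from Propositions \ref{red} and \ref{weak}. With Proposition \ref{tst} and Lemma \ref{iso}, it gives
\begin{equation}\label{plateau}
\lambda_k=(1+o(1))\lambda_k(T)\qquad\text{if }\gamma\to0\text{ and }\gamma\Lambda\to\infty .
\end{equation}
To prove ii), we may pass to a subsequence along which $\gamma\to\gamma_\infty\in[0,\infty]$. If $\gamma_\infty>0$, we use Propositions \ref{red} and \ref{loc}.

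If $\gamma_\infty=0$, by \eqref{plateau} it remains to check that $\kappa_s(\gamma_j)\to1$ for every sequence $\gamma_j\to0$. Consider an auxiliary double well, separable in an eigenbasis of $\Hess V(s)$, with this Hessian at its saddle point. For this potential and for fixed $\gamma_j$, the ratio $\lambda_2/\lambda_2(T)$ tends to $\kappa_s(\gamma_j)$ as $h\to0$. Choose $h_j\to0$ such that the ratio is within $1/j$ of $\kappa_s(\gamma_j)$ and $\gamma_j\Lambda(h_j)\ge j$. By \eqref{plateau}, the ratio tends to $1$ along $(h_j,\gamma_j)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{expl}]
i) We solve \eqref{kappa} for $Q=1-\Pi$, with $\omega=\omega_s$ and $y_1=y\cdot e_s$. Let $\Phi$ be the standard normal distribution function and $\theta_*=\Phi(\omega y_1)$. Then $\theta_*\in\vartheta+\DD_s$. The flow $\e^{tX_s}$ sends $\omega y_1$ to $\omega y_1\cosh\omega t+w_1\sinh\omega t$. The Gaussian average of $\Phi(b+b'w_1)$ is $\Phi(b/\sqrt{1+b'^2})$, so
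$$\Pi\,\e^{tX_s}\theta_*=\theta_*\qquad\text{for all }t .$$
Put $\psi=X_s\theta_*=\omega w_1\Phi'(\omega y_1)$ and
$$u=\frac\gamma2\int_\R\e^{-\gamma|t|}\e^{tX_s}\theta_*\dd t=\theta_*+X_s(\gamma^2-X_s^2)^{-1}\psi\ \in\ \vartheta+\DD_s.$$
Then $\Pi u=\theta_*$ and $X_s^2u=\gamma^2(u-\theta_*)=\gamma^2Qu$. This is the Euler--Lagrange equation of the convex problem \eqref{kappa}. Thus
$$F_s^0\kappa_s(\gamma)=\gamma\big((\gamma^2-X_s^2)^{-1}\psi,\psi\big)_s=\int_0^\infty\e^{-\gamma t}(\e^{tX_s}\psi,\psi)_s\dd t .$$
Write $\mathsf c=\cosh\omega t$, $\mathsf s=\sinh\omega t$ and $r=\omega y_1$. Integrating out the transverse variables, we find
$$(\e^{tX_s}\psi,\psi)_s=\omega F_s^0\int w_1\Phi'(w_1)\int(r\mathsf s+w_1\mathsf c)\,\Phi'(r\mathsf c+w_1\mathsf s)\dd r\dd w_1=\frac{\omega F_s^0}{\mathsf c^2},$$
since the inner integral equals $w_1/\mathsf c^2$. An integration by parts gives the formula for $\kappa_s$.

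Let now $V$ be a separable double well, with the local maximum of $U$ at $0$. If $\gamma|\log h|\to\infty$, the formula for $\lambda_2$ is Theorem \ref{main} ii). Passing to subsequences, it remains to compute $c_{12}$ when $\gamma\to0$.

The basins are $\{\pm x_1>0\}$. For $E>0$, the motion in $(x_1,v_1)$ at energy $U(0)+E$ is periodic, and spends times $\tau_\pm(E)$ on the two sides. The minimum in \eqref{Dfl} can be computed orbit by orbit. By symmetry the minimizer takes the same value at the two crossings. On an interval of length $l$, the minimum of $\int(\varphi^2+\varphi'^2)$ with $\varphi=b$ at both ends is $2b^2\tanh(l/2)$. Optimizing over the value at the crossings, we get
$$c_{12}=(1+o(1))F_s\int_0^\infty\frac{2\,\e^{-\xi}\dd\xi}{\coth(\gamma\tau_+(h\xi)/2)+\coth(\gamma\tau_-(h\xi)/2)} .$$
Now $\tau_\pm(E)=(1+o(1))|\log E|/\omega$ as $E\to0$, and $\tau_\pm(h\xi)\le C(1+\xi+|\log\xi|)|\log h|$. Moreover $\tanh(bl)/\tanh l$ always lies between $1$ and $b$. Dominated convergence gives $c_{12}=(1+o(1))F_s\tanh(\gamma|\log h|/2\omega)$, uniformly in $\gamma$.\medskip

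ii) By Lemma \ref{iso} and a diagonal argument, $(\mathrm I_\ell)$ holds with $\ell=B(h)h^{-\alpha/2}$ for some $B(h)\to\infty$. Then $\gamma\ell\to\infty$, and Proposition \ref{tst} applies.\medskip

iii) The lower bound follows from Proposition \ref{tst} and Lemma \ref{iso}. The volume of $\{H\le E\}$ is a multiple of $\int(E-V)_+^{d/2}\dd x$. For $d\ge2$, its derivative in $E$ is locally bounded and grows polynomially. Hence $\int_{H\ge\sigma}\nu\dd\mu\le Ch^{1-d-\alpha/2}\e^{-\sigma/h}$, and \eqref{osc} gives $I(t)\le C\gamma h^{1-d-\alpha/2}T(a)$ for all $t$.\medskip

iv) We take $d=2$; in higher dimension one adds $\frac12\sum_{k\ge3}x_k^2$. Start from $U(x_1)+x_2^2/2$, where $U$ is an even double well equal to $(|x_1|-1)^2/2$ for $|x_1|\ge1/2$. Put $\sigma=U(0)$, and let $r$ be the distance to $(1,0)$. We modify the potential in the disc $r<1/2$, and in the same way in its image under $x\mapsto-x$.

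The unstable orbit of the saddle enters this disc along the axis $x_2=0$. We add $\eta x_2\chi(x)$, where $\chi\ge0$ is supported in $\{1/4<r<1/2,\ x_1<1\}$ and does not vanish identically on the axis. For small $\eta$ this creates no critical point. The orbit now crosses $r=1/4$ transversally, with angular momentum about $(1,0)$
$$L=\eta\int(1-x_1)\chi\dd t+O(\eta^2)\ne0 ,$$
where the integral is taken along the unperturbed orbit.

The function $\sigma-L^2/2r^2$ is increasing and exceeds $1/32$ at $r=1/4$. Choose $r_0<1/4$ at which it is less than $1/32$. In $r\le1/4$ we can then take for $V$ a smooth radial function with $V'(r)>0$ for $r>0$, equal to $r^2/2$ near $1/4$ and to $r^2/2$ plus a constant near $0$, such that
$$\phi(r)=\sigma-V(r)-L^2/2r^2$$
is positive on $]r_0,1/4]$ and equals $(r-r_0)^4$ near $r_0$. The new potential satisfies Hypothesis \ref{hV}, and it agrees with a separable double well near its three critical points. On the unstable orbit $\dot r^2=2\phi(r)$, so this orbit spirals towards the circle $r=r_0$. There is thus no saddle connection.

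Consider a trajectory issued from the set $\Gamma_R$ of Lemma \ref{iso}. As $V$ is separable for $|x_1|\le1/2$, it reaches $|x_1|=1/2$, and then $r=1/4$, within $O(\sqrt h)$ of the unstable orbit. For $r_0\le r\le1/4$, the conservation of energy and angular momentum gives
$$|\dot r^2/2-\phi(r)|\le\varrho^4,\qquad\varrho=C_Rh^{1/8}.$$
Hence $r$ decreases at least down to $r_0+2\varrho$. Between $r_0+3\varrho$ and $r_0+2\varrho$ we have $|\dot r|\le C\varrho^2$, so this takes a time at least $c/\varrho$. Therefore $(\mathrm I_\ell)$ holds for every $\ell=o(h^{-1/8})$. If $\gamma\gg h^{1/8}$, we can choose such an $\ell$ with $\gamma\ell\to\infty$, and Proposition \ref{tst} applies.
\end{proof}

\section{Return to equilibrium}

We finally describe the solutions. Let $D$ be $\Dl$ in case ii) of Theorem \ref{main}, and $\Df$ in case iii). The preceding sections show that $D$ is admissible. Let $L_D$ be the operator on $\C^n$ which is selfadjoint for $|\cdot|$ and has form $D$. For $D=\Df$, the equation $\dot a+L_Da=0$ is the master equation
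$$M_i\dot a_i=\sum_{j\ne i}c_{ij}(a_j-a_i)$$
for the masses $M_ia_i$ of the wells.

\begin{prop}
For small $h$, all $\gamma>0$ and all $t\ge0$, we have
$$\|\e^{-tP}(1-\Pi_0)\|\le C\e^{-c\eps t}.$$
In cases ii) and iii) of Theorem \ref{main}, uniformly for $t\ge0$ and $u\in L^2(\mu)$,
$$\big\|\e^{-tP}u-\theta_{a(t)}\big\|\le\big(o(1)+C\e^{-c\eps t}\big)\|u\|,\qquad a(t)=\e^{-tL_D}a(u).$$
\end{prop}

\begin{proof}
The restriction $P'$ of $P$ to the range of $1-\Pi_0$ is maximal accretive. Its resolvent is bounded by $C/\eps$ on the imaginary axis, by Theorem \ref{main} i) and the maximum principle in $|z|\le\delta\eps$. The Gearhart--Pr\"uss theorem in the form of \cite{We} states that, if a maximal accretive operator has its resolvent bounded by $1/r$ on this axis, then its semigroup is bounded by $\e^{\pi/2-rt}$. This gives the first estimate.

Let $A$ be the operator $P|_{\HH_0}$, carried to $\C^n$ by $u\mapsto a(u)$. By Proposition \ref{red}, $A$ is selfadjoint for a scalar product equal to $(1+o(1))|\cdot|^2$, and its form is $(1+o(1))D$. Comparing the variational equations for the two resolvents, we find that $(1+tA)^{-1}-(1+tL_D)^{-1}=o(1)$ uniformly in $t\ge0$. The function $\e^{-x}$ is a uniform limit on $[0,\infty[$ of polynomials in $(1+x)^{-1}$. Hence $\e^{-tA}-\e^{-tL_D}=o(1)$ uniformly in $t$.

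It remains to check that $|a((1-\Pi_0)u)|=o(1)\|u\|$. Given $b\in\C^n$, let $u_b\in\HH_0$ be such that $a(u_b)=b$. Since $\theta_b$ is even and $\Pi_0$ is symmetric for $[\cdot,\cdot]$,
$$\big((1-\Pi_0)u,\theta_b\big)=\big[(1-\Pi_0)u,\theta_b-u_b\big]=O(\e^{-c/h})\|u\|\,|b| .\qedhere$$
\end{proof}

\end{document}
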